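\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\nb}[1]{\langle #1\rangle}
\newcommand{\tef}{transcendental entire function}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title[Growth and Eremenko's conjecture]{How slowly can a counterexample to Eremenko's conjecture grow?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eremenko conjectured that the escaping set of a {\tef} has no bounded components. This is false in general, but true for functions of sufficiently small growth. We find the exact threshold. Under two monotonicity assumptions, the conjecture holds for all functions with $\log M(r,f)\le r^{\eps(r)}$ for large $r$ if and only if the series $\sum_n\eps(\exp^n(1))$ converges. In particular, there is an entire function of order zero whose escaping set has a component consisting of a single point.
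\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a {\tef}, with iterates $f^n$ and maximum modulus $M(r,f)=\max_{|z|=r}|f(z)|$. We study the way in which the growth of $M(r,f)$ restricts the topology of the {\it escaping set}
\[
I(f)=\{z: f^n(z)\to\infty\text{ as }n\to\infty\}.
\]
Eremenko~\cite{E} suggested that every component of $I(f)$ is unbounded, and this became known as {\it Eremenko's conjecture}. The strong form of the conjecture asks for a curve in $I(f)$ from each escaping point to $\infty$. It is always true that $I(f)$ has at least one unbounded component~\cite{RS05}.

Growth plays a part in two of the main positive results. The first concerns the class $\B$ of functions whose critical and finite asymptotic values form a bounded set. Rottenfu{\ss}er, R\"uckert, Rempe and Schleicher~\cite{RRRS} proved the strong form of the conjecture for those $f\in\B$ whose {\it order}
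\[
\limsup_{r\to\infty}\frac{\log\log M(r,f)}{\log r}
\]
is finite. Rempe, Rippon and Stallard~\cite{RRS} then showed that the resulting curves, the Devaney hairs, are fast escaping except perhaps at their endpoints. For functions of infinite order in $\B$ the strong form can fail~\cite{RRRS}; see~\cite{Br} for examples whose growth is close to finite order.

The second result needs no assumption on singular values. A connected set $E$ is a {\it spider's web} if $\C$ is an increasing union of bounded simply connected domains whose boundaries lie in $E$. Rippon and Stallard proved the following; see~\cite[Theorem~1.1]{RS13} together with~\cite{RS12}.

\begin{theorem}\label{RS}
Let $f$ be a {\tef} and suppose that $M(r,f)>r$ for $r\ge R_0$. Put
\[
R_{n+1}=M(R_n,f)\quad\text{and}\quad \eps_n=\max_{R_n\le r\le R_{n+1}}\frac{\log\log M(r,f)}{\log r}.
\]
If $\sum\eps_n<\infty$, then $I(f)$ is a spider's web.
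\end{theorem}

Their proof shows that the fast escaping set is a spider's web, and they gave examples showing that the hypothesis is sharp for that conclusion. For those examples of order less than $1/2$, however, $I(f)$ is still a spider's web. More generally, Nicks, Rippon and Stallard~\cite{NRS} proved that this is so for all real functions of order less than $1/2$ with only real zeros, and they conjectured that order less than $1/2$ alone is enough.

Eremenko's conjecture was disproved by Mart\'i-Pete, Rempe and Waterman~\cite{MRW,MRW2}. They used Arakelyan's approximation theorem, which gives no upper bound for the growth of the function. It is therefore natural to ask which growth restrictions imply the conjecture. We answer this question here.

We call $\Phi:[0,\infty)\to(1,\infty)$ a {\it growth function} if, for some $r_\Phi\ge e$, it is constant on $[0,r_\Phi]$ and, on $[r_\Phi,\infty)$,
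\begin{itemize}
\item[(i)] $\Phi(r)/\log r$ is non-decreasing and unbounded;
\item[(ii)] $\eps(r)=\log\Phi(r)/\log r$ is non-increasing.
\end{itemize}
Only large values of $r$ are relevant, and for these (i) is satisfied by $\log M(r,f)$ whenever $f$ is transcendental. We write $e_n=\exp^n(1)$, where $\exp^n$ is the $n$th iterate of $\exp$. Our main result is as follows.

\begin{theorem}\label{main}
Let $\Phi$ be a growth function, and consider the {\tef}s $f$ such that $\log M(r,f)\le\Phi(r)$ for all large $r$. The following are equivalent:
\begin{itemize}
\item[(a)] $\sum_{n\ge1}\eps(e_n)<\infty$;
\item[(b)] for every such $f$, the set $I(f)$ is a spider's web;
\item[(c)] for every such $f$, all components of $I(f)$ are unbounded.
\end{itemize}
\end{theorem}

That (a) implies (b) is a short deduction from Theorem~\ref{RS}. The substance of Theorem~\ref{main} is the following construction.

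\begin{theorem}\label{example}
Let $\Phi$ be a growth function with $\sum\eps(e_n)=\infty$. Then there exist a {\tef} $f$, with non-negative Taylor coefficients, and a point $z_0\in I(f)$ such that
\begin{itemize}
\item[(a)] $\log M(r,f)\le\Phi(r)$ for all large $r$, and $\log M(r,f)\ge\Phi(r)/2$ for an unbounded set of $r$;
\item[(b)] some curve that tends to $\infty$ in both directions meets $I(f)$ exactly at $z_0$;
\item[(c)] each point of $I(f)\setminus\{z_0\}$ is separated from $z_0$ by a curve in $\C\setminus I(f)$ that tends to $\infty$ in both directions.
\end{itemize}
In particular, $\{z_0\}$ is a component of $I(f)$.
\end{theorem}

\begin{corollary}\label{zero}
There is a {\tef} of order zero whose escaping set has a component consisting of a single point.
\end{corollary}

{\it Remarks.}\quad 1. Let $\log^*r$ be the number of logarithms needed to reduce $r$ to $1$, interpolated as in Section~6. The bound
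\[
\log\log M(r,f)\le\frac{\log r}{(\log^*r)^p},\quad\text{for large }r,
\]
implies Eremenko's conjecture if $p>1$, but not if $p=1$.

2. It follows from Corollary~\ref{zero} that the conjecture in~\cite{NRS} is false. The corollary also gives a negative answer to~\cite[Question~7.8]{BR}, which asks whether the strong form of Eremenko's conjecture holds for all functions of finite order.

The plan of placing a single escaping point on an unbounded curve, and isolating this curve by non-escaping curves, comes from~\cite{MRW}. There the isolating curves lie in an attracting basin. That is impossible for order less than $1/2$, where the growth of the iterated minimum modulus (see~\cite{NRS}) forces every unbounded curve to contain points with unbounded orbits. Our curves are instead limits of preimages of one Devaney hair, the positive real axis, onto which they are folded at critical points. Long pieces of them are shortened and then returned to a bounded set, infinitely often. The shortening adapts an idea of Rippon and Stallard~\cite{RS13}, who slowed down orbits on the negative real axis by accumulating small losses with a divergent sum. The use of curves that double back is familiar from~\cite{RRRS}.

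The paper is organised as follows. Section~2 contains notation and three elementary lemmas. In Section~3 we deduce Theorem~\ref{example} from a statement about polynomials, Proposition~\ref{step}. The shortening process is carried out in Section~4, and it is used in Section~5 to prove this proposition. In Section~6 we prove Theorem~\ref{main} and Corollary~\ref{zero}.

\section{Background}

We fix a growth function $\Phi$ and, for entire $g$, put
\[
\|g\|=\sup_{z\in\C}|g(z)|e^{-\Phi(|z|)}.
\]
Every polynomial is $o(e^{\Phi(|z|)})$ as $z\to\infty$. Hence a sequence of polynomials that is Cauchy in this norm converges locally uniformly to an entire function with the same property.

Let $\PP$ be the set of polynomials $P$ of even degree at least $100$, with non-negative coefficients, such that $P(0)>1$ and $P'(0)>2$. For $P\in\PP$ we have $M(r,P)=P(r)>2r+1$. The symbol $P^{-n}$ always denotes the inverse of $P^n|_{[0,\infty)}$.

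We use the chordal metric $\chi(z,w)=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}$, which satisfies
\[
\chi(z,w)\le|z-w|,\quad \chi(z,w)\le1/|z|+1/|w|\quad\text{and}\quad\chi(e^z,e^w)\le|z-w|.
\]
A {\it curve} is a continuous map $\R\to\C$, and inequalities between curves are meant pointwise. Recall that a path can be lifted by a non-constant polynomial, starting from any preimage of its initial point. The lift need not be unique if the path meets a critical value.

We also consider families indexed by $t\in W=[-t_0,t_0]$. A family of curves $\alpha_t$ is {\it continuous} if $\alpha_t(\tau)$ is continuous in $(t,\tau)$. We say that a family of curves $\beta_t$ {\it $\eta$-follows} such a family if $\chi(\beta_t,\alpha_t)\le\eta$ and $(t,\tau)\mapsto\beta_t(\tau)$ is continuous at each point where $|\beta_t(\tau)|\le1/\eta$.

\begin{lemma}\label{lift}
Let $P\in\PP$, $n\in\N$, $0<\eta<1$ and $K\ge100/\eta$. Let $\alpha$ be a curve and $S$ a compact interval such that
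\[
|\alpha|\le K\quad\text{and}\quad|(P^n)'\circ\alpha|\ge1/K\quad\text{on }S,
\]
and $|P^n\circ\alpha|\ge P^n(2/\eta)+2$ outside $S$. Put $M=P^n(K+1)$ and let
\[
0<\eta'\le M^{-10}P'(M+1)^{-n}e^{-\Phi(M+1)}.
\]
\begin{itemize}
\item[(a)] If $Q\in\PP$, $\|Q-P\|\le\eta'$ and $\beta$ is a curve with $\chi(\beta,P^n\circ\alpha)\le\eta'$, then there is a curve $\gamma$ such that
\[
Q^n\circ\gamma=\beta\quad\text{and}\quad\chi(Q^i\circ\gamma,P^i\circ\alpha)\le\eta,\quad\text{for }0\le i\le n.
\]
\item[(b)] Suppose that these hypotheses hold for continuous families $P_t,Q_t,\alpha_t$, with $n,\eta,K,\eta'$ independent of $t$, and that $\beta_t$ $\eta'$-follows $P_t^n\circ\alpha_t$. Then the curves $\gamma_t$ can be chosen to $\eta$-follow $\alpha_t$.
\end{itemize}
\end{lemma}

\begin{proof}
By induction, $|Q^i-P^i|\le\eta'e^{\Phi(M+1)}P'(M+1)^i\le M^{-10}$ for $|z|\le K+1$ and $i\le n$. Let $\tau\in S$. Then $|\beta(\tau)-P^n(\alpha(\tau))|\le2M^{-8}$. On the circle $|z-\alpha(\tau)|=M^{-3}$, the linear term in the expansion of $P^n$ about $\alpha(\tau)$ has modulus at least $M^{-4}$, while the remainder is at most $4M^{-5}$, by Cauchy's estimate. By Rouch\'e's theorem, the equation $Q^n(z)=\beta(\tau)$ has exactly one solution $\gamma(\tau)$ inside this circle. This solution is continuous in $\tau$, and $|Q^i\circ\gamma-P^i\circ\alpha|\le3M^{-2}\le\eta$ on $S$.

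Extend $\gamma$ to $\R$ by lifting $\beta$ in any way. Outside $S$ we have $|\beta|>P^n(2/\eta)+1$. Hence both $|Q^i\circ\gamma|$ and $|P^i\circ\alpha|$ exceed $2/\eta$ there, for $i\le n$. This proves (a).

If $|\gamma_t(\tau)|\le1/\eta$, then $|\beta_t(\tau)|\le1/\eta'$ and $|\alpha_t(\tau)|<2/\eta$. The last inequality persists near $(t,\tau)$, so there $\gamma$ is given by the unique solution found above. This proves (b).
\end{proof}

The following curves are the main objects in the construction.

\begin{definition}
A {\it fold} of $P\in\PP$, of {\it height} $a\ge1$, is an injective curve $\Lambda:\R\to\C\setminus\R$ such that
\[
P(\Lambda(\tau))=a+\tau^2,\quad\text{for }\tau\in\R,
\]
$\Lambda(0)$ is a simple critical point of $P$, and $\Lambda$ contains no other critical point of $P$.
\end{definition}

\begin{lemma}\label{generic}
Let $\Lambda$ be a fold of $Q\in\PP$ and let $n\in\N$. For all but finitely many $\sigma\in\R$, the curve $\Lambda-\sigma$ contains no critical value of the $n$th iterate of $z\mapsto Q(z+\sigma)$.
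\end{lemma}

\begin{proof}
These critical values have the form $u_i(\sigma)-\sigma$, $0\le i<n$, where $u_0=v+\sigma$ for a critical value $v$ of $Q$, and $u_{i+1}=Q(u_i)+\sigma$. Each $u_i$ is a non-constant polynomial in $\sigma$ with positive leading coefficient. Suppose that $u_i(\sigma)\in\Lambda$ for infinitely many real $\sigma$. Then $Q(u_i(\sigma))$ is real for all real $\sigma$. For large positive $\sigma$ we have $|\arg u_i(\sigma)|<\pi/\deg Q$, and in this sector $Q$ is real only on the real axis. So $u_i$ is a real polynomial, which is impossible since $\Lambda$ does not meet~$\R$.
\end{proof}

For $r>0$ we write $\nb r=[r/e,er]$.

\begin{lemma}\label{shadow}
Let $0<r_0\le r_1\le\dots\le r_m$. Suppose that $g(r)\ge r$ and $rg'(r)/g(r)\ge4$, for $r\ge r_0/e$, and that $|\log g(r_i)-\log r_{i+1}|\le1$, for $i<m$. Then
\[
g^m(\nb{r_0})\supset[r_m\exp(-3^m),r_m\exp(3^m)].
\]
\end{lemma}

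\begin{proof}
Since $4\cdot3^i-1\ge3^{i+1}$, induction gives $g^i(r_0/e)\le r_i\exp(-3^i)$ and $g^i(er_0)\ge r_i\exp(3^i)$.
\end{proof}

\section{Proof of Theorem~\ref{example}}

In Sections~3 to~5 we assume that $\sum\eps(e_n)=\infty$. We deduce Theorem~\ref{example} from the next result, which is proved in Section~5. It replaces a fold by two nearby curves that are folded later, at a prescribed place. There is also the option ($\kappa=1$) of sending the arc between the old and new folding points to a bounded set.

\begin{proposition}\label{step}
Let $\Lambda$ be a fold of $P\in\PP$ of height $a$, and let $b>0$, $\eta>0$ and $\kappa\in\{0,1\}$. Then there exist $Q\in\PP$, a fold $\Lambda^*$ of $Q$ that contains no critical value of any iterate of $Q$, a number $n\in\N$, a homeomorphism $h:\R\to\R$ and curves $\gamma^+,\gamma^-$ such that
\begin{itemize}
\item[(a)] $\|Q-P\|\le\eta$, and $\log Q(r)>\Phi(r)/2$ for some $r>1/\eta$;
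\item[(b)] $Q^n\circ\gamma^\pm=\Lambda^*\circ h$, and $\chi(\gamma^\pm(\tau),\Lambda(\pm\tau))\le\eta$ for $\tau\in\R$;
\item[(c)] $|h^{-1}(0)-b|\le\eta$;
\item[(d)] $|Q^i(\gamma^\pm(\tau))|>\min\{a+\tau^2,1/\eta\}-1$, for $\tau\in\R$ and $1\le i\le n$;
\item[(e)] $Q^{n+1}(\gamma^\pm(\tau))>1/\eta$ if $\kappa=0$ or $\tau\le0$;
\item[(f)] $1\le Q^{n+1}(\gamma^\pm(\tau))\le Q(1)$ if $\kappa=1$ and $\eta\le\tau\le b$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{example}]
After $j$ steps of the construction we have a polynomial $P_j\in\PP$, an integer $N_j$, a fold $\Lambda_j$ of $P_j$ containing no critical value of $P_j^{N_j}$, and a finite list of curves $\Gamma_0,\Gamma_1,\dots$. Each curve $L$ in the list satisfies
\[
P_j^{N_j}\circ L=\Lambda_j\circ g_L,
\]
where $g_L$ is a homeomorphism of $\R$. Thus $L$ is injective and tends to $\infty$ in both directions. We call $g_L^{-1}(0)$ the {\it pivot} of $L$. We start with any fold $\Lambda_0$ of any $P_0\in\PP$ (an example is given after Lemma~\ref{p}), with $N_0=0$ and with the single curve $\Gamma_0=\Lambda_0$.

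A step consists of applying Proposition~\ref{step} to $P_j$ and $\Lambda_j$, and putting $P_{j+1}=Q$, $\Lambda_{j+1}=\Lambda^*$ and $N_{j+1}=N_j+n$. If $\eta$ is small enough, then Lemma~\ref{lift} gives two {\it children} $L^+,L^-$ of each curve $L$, as close to $L$ in the chordal metric as we wish, with
\[
Q^{N_j}\circ L^\pm=\gamma^\pm\circ(\pm g_L),\quad\text{so that}\quad g_{L^\pm}=h\circ(\pm g_L).
\]
For small $\eta$ the curves $\gamma^\pm$ are different lifts of the same injective curve, which contains no critical value of $Q^n$. They are therefore disjoint, and so are $L^+$ and $L^-$. Each curve in the list is now replaced by one of its children. We always observe the following rule:
\begin{equation}\label{rule}
\text{if }\kappa=1,\text{ then the sign chosen for }\Gamma_0\text{ satisfies }\pm g_{\Gamma_0}(0)\le0.
\end{equation}
We also take $\eta<1/(j+1)$. By~(e) and induction, we then have $P_j^{N_j+1}(\Gamma_0(0))>j$ after $j$ steps. So, by~(d), after $j+1$ steps we have
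\begin{equation}\label{escape}
|P_{j+1}^i(\Gamma_0(0))|>j-1,\quad\text{for }N_j<i\le N_{j+1}.
\end{equation}
We combine steps into two operations.

{\it Returning an interval.} Let $L$ be in the list and let $S$ be a compact interval, with $0\notin S$ if $L=\Gamma_0$. By~(c), a step with $\kappa=0$ moves the pivot of $L$ into any prescribed open interval. We move it off $S$ and, if $L=\Gamma_0$, to a point strictly between $0$ and $S$. Next we make a step with $\kappa=1$, $b=\max_S|g_L|$ and $\eta<\min_S|g_L|$, and choose the sign for $L$ so that $\pm g_L>0$ on $S$. If $L=\Gamma_0$, then this choice satisfies~\eqref{rule}. Otherwise we are free to choose the sign for $\Gamma_0$ so that it does. By~(f), if $j$ steps have now been made in total, then
\begin{equation}\label{return}
|P_j^{N_j+1}\circ L|<P_j(1)+1\quad\text{on }S.
\end{equation}

{\it Creating a curve.} We make a step with $\kappa=0$ and keep both children $\alpha,\beta$ of $L=\Gamma_0$. One becomes $\Gamma_0$ and the other is added to the list as $\Gamma_k$, say. To decide which is which, let $\omega(\alpha,\beta)$ denote the change in $\arg(\alpha(\tau)-\beta(0))$ as $\tau$ runs from $-1$ to $1$. We claim that, for small $\eta$,
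\begin{equation}\label{sides}
|\omega(\alpha,\beta)-\omega(\beta,\alpha)|>6.
\end{equation}
Indeed, $\alpha(\sigma)-\beta(\tau)$ has a continuous argument $\vartheta(\sigma,\tau)$ on $[-1,1]^2$, and $L(\sigma)-L(\tau)$ has a continuous argument $\vartheta_0(\sigma,\tau)$ for $\sigma>\tau$. We may assume that $\vartheta$ is close to $\vartheta_0$ where $\sigma-\tau\ge1$. Where $\tau-\sigma\ge1$, it is then close to $\vartheta_0(\tau,\sigma)+l\pi$ for some odd integer $l$. Hence
\[
\omega(\beta,\alpha)-\omega(\alpha,\beta)=\vartheta(0,1)-\vartheta(0,-1)-\vartheta(1,0)+\vartheta(-1,0)
\]
is close to $2l\pi$, which proves~\eqref{sides}. So we can assign the two children in such a way that the current value $w_k$ of $\omega(\Gamma_k,\Gamma_0)$ satisfies $|w_k-w_{k-1}|>3$, where $w_0=0$. We record the conditions
\begin{equation}\label{wk}
\Gamma_0(0)\notin\Gamma_k([-1,1])\quad\text{and}\quad|\omega(\Gamma_k,\Gamma_0)-w_k|<1.
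\end{equation}

For $k=1,2,\dots$ in turn, we create $\Gamma_k$, return $[-k,k]$ on each of $\Gamma_1,\dots,\Gamma_k$, and return $[1/k,k+1]$ and $[-k-1,-1/k]$ on $\Gamma_0$. Each step imposes finitely many conditions of the types \eqref{escape}, \eqref{return}, \eqref{wk} and $\log P_j(r)>\Phi(r)/2$. These conditions are open with respect to the norm and to locally uniform convergence of the curves. So we can let the numbers $\eta$ decrease so quickly that the following all hold.
\begin{itemize}
\item The sequence $(P_j)$ converges in norm to an entire function $f$.
\item At step $j$, each child is within chordal distance $2^{-j}$ of its parent on $\R$, and within Euclidean distance $2^{-j}$ of it on $[-j,j]$.
\item All the conditions remain true for $f$ and the limit curves.
\end{itemize}
From now on $\Gamma_0,\Gamma_1,\dots$ denote the limit curves. They tend to $\infty$ in both directions, and $\Gamma_k\to\Gamma_0$ uniformly in the chordal metric.

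Part~(a) of the theorem is now clear, and it shows that $f$ is transcendental. By~\eqref{escape}, the point $z_0=\Gamma_0(0)$ belongs to $I(f)$. By~\eqref{return}, no point $\Gamma_k(\tau)$ with $(k,\tau)\ne(0,0)$ belongs to $I(f)$. This proves part~(b).

Finally, let $z_1\in I(f)\setminus\{z_0\}$ and suppose that none of the curves $\Gamma_k$, $k\ge1$, separates $z_1$ from $z_0$. Then, for each $k\ge1$, the total change in
\[
\arg\frac{\Gamma_k(\tau)-z_0}{\Gamma_k(\tau)-z_1}
\]
over $\R$ is zero. The changes over $(-\infty,-1]$ and $[1,\infty)$ converge as $k\to\infty$, because $\Gamma_0$ omits $z_0$ and $z_1$ there. The change in $\arg(\Gamma_k-z_1)$ over $[-1,1]$ also converges. Hence $\omega(\Gamma_k,\Gamma_0)$ converges. But consecutive terms of this sequence differ by more than~$1$, by~\eqref{wk}. This contradiction proves part~(c).
\end{proof}

\section{Shortening and folding a Devaney hair}

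We shall modify a polynomial by composing it on the right with polynomials that are close to the identity on a large disc. Throughout this section $C$ denotes an absolute constant, not always the same one.

\begin{lemma}\label{p}
For large $k\in\N$, the polynomial
\[
p(u)=\frac{(u^2+2)^k(u^2+1)^2}{4\cdot3^k}
\]
has all its critical values in $[0,1)$, and there is a curve $u(\xi)$ in the upper half-plane, with $\re u(\xi)=\xi$ and $u(0)=i$, such that
\begin{itemize}
\item[(a)] $p(u(\xi))$ is real and even, and decreases strictly from $0$ to $-\infty$ on $[0,\infty)$, and $p'(u(\xi))\ne0$ for $\xi\ne0$;
\item[(b)] $1/C\le|u(\xi)-1|/(|\xi-1|+1/k)\le C$, for $\xi\in\R$;
\item[(c)] $|p(u(\xi))|\le Ce^{-k(1-\xi)/3}$ for $0\le\xi\le1$, and $|p(u(\xi))|\ge1/2$ for $\xi\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $p(u)=q(u^2)/q(1)$, where $q(w)=(w+2)^k(w+1)^2$. The critical points of $q$ lie in $[-2,-1]$, and this gives the statement about critical values.

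On each horizontal line in the upper half-plane, $k\arg(w+2)+2\arg(w+1)$ decreases strictly from $(k+2)\pi$ to $0$. The points $w=w_1+iw_2$ at which it equals $\pi$ therefore form an arc $\Sigma$. On $\Sigma$ we have $q<0$ and $\arg(w+2)\le\pi/(k+2)\le\arg(w+1)<\pi/2$, so
\begin{equation}\label{Sigma}
0<2(w_1+1)/k\le w_2\le4(w_1+2)/k.
\end{equation}
Thus $\Sigma$ runs from $-1$ to $\infty$. On $\Sigma$, the function $q'/q=k/(w+2)+2/(w+1)$ has positive real part and negative imaginary part, and $(q'/q)\,dw$ is real. Hence $w_1$, $w_2$ and $|q|$ increase together, and $\re\sqrt w$ increases strictly from $0$ to $\infty$. For $\xi>0$ let $u(\xi)$ be the point of $\sqrt\Sigma$ with real part $\xi$, and put $u(0)=i$ and $u(-\xi)=-\overline{u(\xi)}$. Then (a) holds.

Write $u(\xi)=\xi+i\upsilon$, where $\xi\ge0$, so $w_1=\xi^2-\upsilon^2$ and $w_2=2\xi\upsilon$. By~\eqref{Sigma}, we have $\upsilon^2\le1+\xi^2$, and $\xi/(2k)\le\upsilon\le18\xi/k$ for $\xi\ge1/2$. This gives (b). For $0\le\xi\le1$ we have $|w+1|\le4$ and $|w+2|/3\le1-(1-\xi)/3+4/k$, while for $\xi=1$ we have $w_1\ge1-C/k^2$. Together with (a), this gives (c).
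\end{proof}

Given $R>0$, we define
\[
A(z)=s\,p(1+z/R)^\kappa\bigl(p(1+z/R)-1\bigr),\quad\text{where }s=R/p'(1),
\]
in two situations. For a {\it slowing factor}, $\kappa=0$ and $p(u)=(u^D+u)/2$, where $D\ge3$ is odd. For a {\it folding factor}, $\kappa\in\{0,1\}$ and $p$ is as in Lemma~\ref{p}.

In both cases $A$ has non-negative coefficients, $A(0)=0$ and $A'(0)=1$. The critical points, and hence the critical values, of $(u^D+u)/2$ lie in the unit disc. So in both cases $A$ has no critical values in the open right half-plane, and the inverse of $A|_{(0,\infty)}$ extends to a univalent function $B$ there. Since $B$ omits $0$, Koebe's theorem gives
\begin{equation}\label{Koebe}
|wB'(w)/B(w)|\le4|w|/\re w.
\end{equation}
For a folding factor we also put
\begin{equation}\label{Lambda0}
\Lambda^0(\xi)=R(u(\xi)-1).
\end{equation}
Each half of $\Lambda^0$ is mapped by $A$ homeomorphically onto $(-\infty,-s]$ if $\kappa=0$, and onto $[0,\infty)$ if $\kappa=1$. The only critical point of $A$ on $\Lambda^0$ is $\Lambda^0(0)$, and it is simple. In particular, if $\kappa=1$, then $\Lambda^0$ can be reparametrised as a fold of $2+3A\in\PP$.

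We now describe the data on which these factors act.

\begin{definition}
A {\it state} $(P_t,K,x,y,\eta)$ consists of a continuous family $P_t\in\PP$, $t\in W$, with fixed degree $d$ and fixed leading coefficient $c$, and numbers such that
\[
K\ge\max\{d,1/c,\sup_tP_t(1)\},\quad x\ge\exp(K^2),\quad y\ge ex,\quad0<\eta<1.
\]
We also require $x$ to exceed a constant, depending only on $\Phi$, which is large enough for the estimates below. The {\it size} of the state is $H=\max\{y,1/\eta,\sup_t\|P_t\|\}$.

A {\it V-family} for the state is a continuous family $\varrho_t:\R\to(0,\infty)$ such that each $\varrho_t$ decreases strictly on $(-\infty,1]$, increases strictly on $[1,\infty)$, tends to $\infty$ in both directions, and satisfies $\varrho_t(1)\in\nb x$ and $\varrho_t(0)\in\nb y$.
\end{definition}

Consider a state. The bounds on the coefficients give
\begin{equation}\label{far}
\left|\frac{P_t(z)}{cz^d}-1\right|\le\frac1{K^2}\quad\text{and}\quad\left|\frac{zP_t'(z)}{P_t(z)}-d\right|\le1,\quad\text{for }|z|\ge K^4.
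\end{equation}
We call $n\in\N$ {\it suitable} if $e_n\ge\exp^4(H)$ and $\eps(e_{n+1})\ge1/n^2$. Given a suitable $n$, let $m$ be the least integer with $P_0^m(y)\ge2e_n$, and put
\[
X=P_0^m(x),\quad Y=2R=P_0^m(y),\quad\theta=\tfrac1{10}\min\{\eps(e_{n+1}),1\}.
\]
Since $r^{d-1}\le P_0(r)\le r^{d+1}$ for $r\ge x$, and $d\le H$, we have
\begin{equation}\label{m}
e_n\le R\le e_{n+1},\quad H\le m\le R\quad\text{and}\quad H\le\log\log R\le m^2.
\end{equation}
Also $\log(Y/X)\ge4^m$, by~\eqref{far}, and $\theta\ge1/(10n^2)\ge1/\log\log R$. Hence
\begin{equation}\label{large}
Y/X\ge(\log R)^{10}\quad\text{and}\quad R^{\theta/2}\ge(\log R)^{10}.
\end{equation}
We put $Q_t=P_t\circ A$, where $A$ is chosen as follows, with this value of $R$.

{\it Slowing case: $Y/X>R^\theta$.} Then $A$ is the slowing factor in which $D$ is the largest odd integer with $D+1\le R^\theta/100$. Note that $s=Y/(D+1)\ge100X$.

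{\it Folding case: $Y/X\le R^\theta$.} Then $A$ is a folding factor with $k=\lfloor Y/X\rfloor$.

\begin{lemma}\label{common}
In both cases the following hold.
\begin{itemize}
\item[(a)] $Q_t\in\PP$, $Q_t\ge P_t$ on $[0,\infty)$, $Q_t(1)\le2K$ and $\|Q_t-P_t\|\le R^{-1/5}$.
\item[(b)] If $|\log(r/X)|\le3^m$, then $Q_t^{-m}(r)\in\nb x$. If $|\log(r/Y)|\le3^m$, then $Q_t^{-m}(r)\in\nb y$.
\item[(c)] Let $z_t$ and $r_t$ be continuous families of curves with $r_t\ge X/4$, $0\le\arg z_t\le\pi$ and $|\log z_t-\log r_t|\le C$. Then there is a continuous family $\alpha_t$ such that $Q_t^m\circ\alpha_t=z_t$,
\[
\chi(\alpha_t,Q_t^{-m}\circ r_t)\le\eta/2,\quad|\alpha_t|\le2r_t,\quad|(Q_t^m)'\circ\alpha_t|\ge1,
\]
and $|Q_t^i\circ\alpha_t|\ge\sqrt x$ for $0\le i\le m$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\deg A\le5R^\theta$ and $s\ge R^{4/5}$. Since $\deg p\le3p'(1)$, we also have $|A(z)|\le Cs$ for $|z|\le s$. By Schwarz's lemma,
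\begin{equation}\label{near}
|A(z)-z|\le C|z|^2/s\le R^{-1/4},\quad\text{for }|z|\le R^{1/4}.
\end{equation}
Hence $Q_t(1)\le2K$ and, for $|z|=r\le R^{1/4}$,
\[
|Q_t(z)-P_t(z)|\le2dR^{-1/4}P_t(\max\{r,1\})\le2H^2R^{-1/4}e^{\Phi(r)}\le R^{-1/5}e^{\Phi(r)}.
\]
For $|z|=r\ge R^{1/4}$, the two properties of $\Phi$ and~\eqref{large} give
\[
\frac{\Phi(r)}{\log r}\ge\frac{\Phi(R^{1/4})}{\log R}\ge\frac{R^{\eps(R)/4}}{\log R}\ge R^{2\theta},
\]
so $|Q_t(z)-P_t(z)|\le4Kr^{5HR^\theta}\le R^{-1}e^{\Phi(r)}$. The rest of (a) is clear.

For $r\ge K^4$ we have $rQ_t'(r)/Q_t(r)\ge d-1$. For $i<m$, the points $r=P_0^i(x)$ and $r=P_0^i(y)$ are at most $R^{1/4}$, so they satisfy $|\log Q_t(r)-\log P_0(r)|\le1$, by~\eqref{far} and~\eqref{near}. Thus (b) follows from Lemma~\ref{shadow}.

For (c), let $\Pi=\{w:\re w>\log x,\ |\im w|<4\}$. Since $P_t(K^4)<x$, it follows from~\eqref{far} that there is a holomorphic function $\psi_t$ in $\Pi$, real on the real axis, with $P_t(\exp\psi_t(w))=e^w$ and $|\psi_t'|\le1/99$. In particular, $|\im\psi_t|\le4/99$. By~\eqref{Koebe}, the function $\varphi_t=\log B(\exp\psi_t)$, which is real on the real axis, satisfies
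\[
Q_t(\exp\varphi_t(w))=e^w\quad\text{and}\quad|\varphi_t'(w)|\le1/4,\quad\text{for }w\in\Pi.
\]
By (b), we have $Q_t^{-m}\circ r_t\ge x/e$, and so $Q_t^{-i}\circ r_t\ge x^2$ for $0\le i<m$. It follows by induction that $\varphi_t^i(\log z_t)\in\Pi$ for $i<m$, and that
\[
|\varphi_t^i(\log z_t)-\log(Q_t^{-i}\circ r_t)|\le C4^{-i},\quad\text{for }i\le m.
\]
Put $\alpha_t=\exp\varphi_t^m(\log z_t)$. Then $|(Q_t^m)'\circ\alpha_t|\ge4^m|z_t/\alpha_t|$, and all the assertions follow because $m\ge H\ge1/\eta$.
\end{proof}

The next lemma shows that a slowing factor leads to a new state, and that the size increases by only a bounded number of exponentiations.

\begin{lemma}\label{slow}
In the slowing case, put
\[
\ell=\lfloor4R\rfloor,\quad K^*=e^R,\quad x^*=Q_0^\ell(-X),\quad y^*=Q_0^\ell(-Y),\quad\eta^*=1/\exp^6(R).
\]
\begin{itemize}
\item[(a)] $(Q_t,K^*,x^*,y^*,\eta^*)$ is a state, of size $\exp^6(R)$.
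\item[(b)] There is a continuous family of strictly increasing unbounded functions $h_t$ on $[x^*/e,\infty)$, with $h_t(\nb{x^*})\subset\nb x$ and $h_t(\nb{y^*})\subset\nb y$, that has the following property. Let $\widetilde Q_t\in\PP$ be a continuous family with $\|\widetilde Q_t-Q_t\|\le\eta^*$, and let $\beta_t^*$ $\eta^*$-follow a V-family $\varrho_t$ for the new state. Then there are curves $\beta_t$ that $\eta$-follow $h_t\circ\varrho_t$ and satisfy
\[
\widetilde Q_t^{m+\ell}\circ\beta_t=\beta_t^*\quad\text{and}\quad\chi(\widetilde Q_t^i\circ\beta_t,\infty)\le\eta+x^{-1/2},\quad\text{for }0\le i\le m+\ell.
\]
\item[(c)] Let $d_*=dD$, $\lambda=\log y/\log x$ and $\lambda_*=\log y^*/\log x^*$. If $\nu$ is an integer with $0\le\nu\le R$ and $\lambda/d^{\nu+1}\le1/10$, then
\[
\frac{\lambda_*}{d_*^{\,\nu}}\le\frac{\lambda}{d^\nu}\cdot\frac{1-\theta/2}{1-1/K-2\lambda/d^{\nu+1}}.
\]
\end{itemize}
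\end{lemma}

\begin{proof}
On $\R$ we have $A'\ge1/(D+1)$, and on $[-s/10,0]$ we have $4/5\le A'\le1$. Also,
\[
A(-R)=-s,\quad A(-2R)=-2s\quad\text{and}\quad A(-3R)\le-4s.
\]
Put $F_t(r)=Q_t(-r)$, for $r\ge X/4$. Since $d$ is even, it follows from~\eqref{far} that $F_t'(r)\ge1/R$ and $F_t(r)\ge\max\{x,r/R\}$. It also follows that $F_{t'}(r')\ge eF_t(r)$, for all $t,t'$, whenever $|A(-r')|\ge2|A(-r)|$. This applies when $(r,r')$ is one of
\[
(X/4,X),\quad(X,4X),\quad(X,Y),\quad(R,Y),\quad(Y,3R).
\]
In particular, $y^*\ge ex^*$. Now $|\log Q_t-\log Q_0|\le1$ on $[K^4,\infty)$. So, by Lemma~\ref{shadow}, the function $G_t=Q_t^{\ell-1}\circ F_t$ satisfies
\begin{equation}\label{G}
G_t([X/4,4X])\supset\nb{x^*}\quad\text{and}\quad G_t([R,3R])\supset\nb{y^*}.
\end{equation}

The degree of $Q_t$ is $d_*\le HR^{1/10}$ and its leading coefficient is at least $K^{-1}R^{-d_*}\ge e^{-R}$. Next, $\log x^*\ge2^{\ell-1}\ge(K^*)^2$. Finally, $Q_t(r)\le r^{R/2}$ for $r\ge2$, and $m+\ell\le5R$. Hence the number $T=R^{R^{5R}}$ exceeds both $y^*$ and $Q_t^{m+\ell}(4/\eta)+2$. This proves (a).

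Put $h_t=Q_t^{-m}\circ G_t^{-1}$. The inclusions in (b) follow from~\eqref{G} and Lemma~\ref{common}(b). Apply Lemma~\ref{common}(c) with $r_t=G_t^{-1}\circ\varrho_t$ and $z_t=-r_t$. The resulting curves satisfy
\[
Q_t^{m+\ell}\circ\alpha_t=\varrho_t,\quad\chi(\alpha_t,h_t\circ\varrho_t)\le\eta/2,\quad|\alpha_t|\le2R\varrho_t,\quad|(Q_t^{m+\ell})'\circ\alpha_t|\ge1/R,
\]
and $|Q_t^i\circ\alpha_t|\ge\sqrt x$ for $i\le m+\ell$. We now apply Lemma~\ref{lift} to $Q_t^{m+\ell}$ and $\alpha_t$, with $S=\{\xi:\varrho_t(\xi)\le T\}$ and with $\eta/2$ and $2RT$ in place of $\eta$ and $K$. The number $M$ in that lemma is at most $\exp^3(R)$, and $\Phi(r)\le e^r$ for large $r$. So we can take $\eta'=\eta^*$, and (b) follows.

To prove (c), we use the bounds $K^{-1}(r/R)^{d_*}\le Q_0(r)\le2Kr^{d_*}$, for $r\ge1$, in the form
\begin{equation}\label{two}
\begin{split}
\log Q_0(r)+1&\le d_*(\log r+1),\\
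\log Q_0(r)-2\log Y&\ge d_*(\log r-2\log Y).
\end{split}
\end{equation}
We have $Q_0(-Y)=P_0(-2s)\le K(400YR^{-\theta})^d$. By~\eqref{large} and~\eqref{two},
\begin{equation}\label{upper}
\log y^*\le d_*^{\ell-1}d\,(1-\theta/2)\log Y.
\end{equation}
On the other hand, $Q_0(-X)\ge P_0(X/4)$, and $Q_0\ge P_0$ on $[0,\infty)$, so
\[
x^*\ge Q_0^{\ell-1-\nu}\bigl(P_0^{\nu+1}(X/4)\bigr).
\]
By~\eqref{far}, we have $|d^{-i}\log P_0^i(r)-\log r|\le K/100$, for $r\ge K^4$ and $i\in\N$. Applying this to $r=x$, $y$ and $X/4$, and recalling that $\log x\ge K^2$, we obtain
\[
\log P_0^{\nu+1}(X/4)\ge(1-1/K)\,d^{\nu+1}\lambda^{-1}\log Y.
\]
Hence, by~\eqref{two},
\[
\log x^*\ge d_*^{\ell-1-\nu}\bigl((1-1/K)\,d^{\nu+1}\lambda^{-1}-2\bigr)\log Y.
\]
Dividing~\eqref{upper} by this inequality gives (c).
\end{proof}

We now show that the folding case is reached after finitely many slowing factors. This is the only place where the divergence of $\sum\eps(e_n)$ is used.

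\begin{proposition}\label{chain}
Let $(P_t,K,x,y,\eta)$ be a state and let $\kappa\in\{0,1\}$. Then there exist a continuous family $\widetilde Q_t\in\PP$, a curve $\widetilde\Lambda$, numbers $N\in\N$ and $\xi_1\in(0,1)$, a V-family $\varrho_t$ with $\varrho_t(\xi_1)\in\nb x$, and curves $\beta_t$ that $\eta$-follow $\varrho_t$, such that
\begin{itemize}
\item[(a)] $\|\widetilde Q_t-P_t\|\le\eta$, and $\widetilde Q_t\ge P_t$ on $[0,\infty)$;
\item[(b)] after a reparametrisation that fixes $0$, the curve $\widetilde\Lambda$ is a fold of $\widetilde Q_t$, and for almost every $t$ it contains no critical value of any iterate of $\widetilde Q_t$;
\item[(c)] $\widetilde Q_t^N\circ\beta_t=\widetilde\Lambda$, and $\chi(\widetilde Q_t^i\circ\beta_t,\infty)\le\eta+x^{-1/2}$ for $0\le i\le N$;
\item[(d)] $\widetilde Q_t(\widetilde\Lambda(\xi))\ge x$ if $\kappa=0$ or $\xi\ge1$;
\item[(e)] $\widetilde Q_t(\widetilde\Lambda(\xi))\le\widetilde Q_t(1)$ if $\kappa=1$ and $0\le\xi\le\xi_1$.
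\end{itemize}
\end{proposition}

\begin{proof}
The series $\sum\min\{\eps(e_{n+1}),1\}$ still diverges when the terms less than $1/n^2$ are removed, and so it diverges along some residue class modulo $11$. Hence there are integers $n_j$ such that $n_1$ is suitable for the given state and
\[
n_{j+1}\ge n_j+11,\quad\eps(e_{n_j+1})\ge1/n_j^2,\quad\sum_j\min\{\eps(e_{n_j+1}),1\}=\infty.
\]
Call the given state the first state. If the $j$th state $(P_{j,t},K_j,x_j,y_j,\eta_j)$ and the integer $n_j$ give the slowing case, then Lemma~\ref{slow} defines the next state. The integer $n_{j+1}$ is suitable for this state, since $R_j\le e_{n_j+1}$.

Suppose that this process continues for ever, and put $\mu_j(\nu)=\lambda_j/d_j^{\,\nu}$. We claim that, for $0\le\nu\le R_1$,
\begin{equation}\label{descent}
\mu_j(\nu+1)\le1/10\text{ for some }j\quad\Longrightarrow\quad\mu_i(\nu)\to0\text{ as }i\to\infty.
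\end{equation}
Indeed, Lemma~\ref{slow}(c) gives $\mu_{j+1}(\nu)\le2\mu_j(\nu)$, so
\[
\mu_{j+1}(\nu+1)\le2\mu_j(\nu+1)/D_j\le\mu_j(\nu+1)/2.
\]
Thus Lemma~\ref{slow}(c) applies at all later steps, and $\sum_i(1/K_i+2\mu_i(\nu+1))<\infty$. Since $\sum\theta_i=\infty$, we obtain~\eqref{descent} by multiplying the inequalities in that lemma. Now $\mu_1(\nu+1)\le1/10$ for $\nu=\lfloor R_1\rfloor$. By repeated use of~\eqref{descent} we deduce that $\lambda_i=\mu_i(0)\to0$. This is impossible because $\lambda_i>1$.

So the folding case occurs for some state, the $q$th say. Let $R,X,m,k,s$ and $Q_t=P_{q,t}\circ A$ refer to this step, with the given value of $\kappa$. Let $\Lambda^0$ be as in~\eqref{Lambda0}. We have $P_{q,t}'\ne0$ on $[0,\infty)$ and, by~\eqref{far}, on $(-\infty,-s]$. Hence $\Lambda^0$ is a fold of $Q_t$ after reparametrisation. Put
\[
r(\xi)=R(|\xi-1|+1/k)\quad\text{and}\quad\xi_1=1-(\log R)^2/k.
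\]
Then $\xi_1\in(0,1)$, by~\eqref{large}. The values $r(1)$ and $r(\xi_1)$ lie in $[X/2,2X(\log R)^2]$, and $r(0)\in[R,2R]$. By~\eqref{m} and Lemma~\ref{common}(b), the curves $\varrho_{q,t}=Q_t^{-m}\circ r$ form a V-family for the $q$th state, with $\varrho_{q,t}(\xi_1)\in\nb{x_q}$. By Lemma~\ref{p}(b), we can apply Lemma~\ref{common}(c) to $\Lambda^0$ and $r$. Let $\alpha_t$ be the resulting curves.

For small $\sigma>0$, define
\[
\widetilde Q_t(z)=Q_t(z+\sigma)\quad\text{and}\quad\widetilde\Lambda=\Lambda^0-\sigma.
\]
For each $n$, the set of pairs $(t,\sigma)$ for which $\widetilde\Lambda$ contains a critical value of $\widetilde Q_t^n$ is closed. By Lemma~\ref{generic} and Fubini's theorem, it has measure zero. So (b) holds for almost every $\sigma$. We choose such a $\sigma$ so small that two further conditions hold. The first is that $\|\widetilde Q_t-Q_t\|\le\eta_q/2$. By Lemma~\ref{common}(a), this implies that
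\begin{equation}\label{total}
\|\widetilde Q_t-P_{j,t}\|\le\eta_q/2+\sum_{i=j}^qR_i^{-1/5}\le\eta_j,\quad\text{for }1\le j\le q,
\end{equation}
which gives (a). The second is that Lemma~\ref{lift}, applied to $Q_t^m$ and $\alpha_t$ with accuracy $\eta_q/2$, gives lifts of $\widetilde\Lambda$ by $\widetilde Q_t^m$. This is possible uniformly in $t$, since $|\alpha_t|\le2r$ and $|(Q_t^m)'\circ\alpha_t|\ge1$.

These lifts $\eta_q$-follow $\varrho_{q,t}$. In view of~\eqref{total}, we can now apply Lemma~\ref{slow}(b) for $j=q-1,\dots,1$ in turn. This gives the curves $\beta_t$, the V-family $\varrho_t=h_{1,t}\circ\dots\circ h_{q-1,t}\circ\varrho_{q,t}$ and property (c).

Finally, $\widetilde Q_t\circ\widetilde\Lambda=P_{q,t}\circ A\circ\Lambda^0$. By Lemma~\ref{p}(c), in the situation of (d) we have $|A(\Lambda^0(\xi))|\ge s/2\ge x_q$. In the situation of (e) we have
\[
0\le A(\Lambda^0(\xi))\le CR\exp(-(\log R)^2/3)\le1.
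\]
This proves (d) and (e).
\end{proof}

\section{Proof of Proposition~\ref{step}}

We use Proposition~\ref{chain} to produce a curve that runs in along the positive real axis, turns just to the left of the critical value $a$, and runs out again. We then choose $t$ so that the critical value lies between the two legs of this curve. The two preimages of the curve near $\Lambda$ then follow $\Lambda$ from one end to the other.

We may assume that $\eta<1$. Choose $T>b+1$ with $T^2>P(2/\eta)+2$. The curve $\Lambda$ extends holomorphically to a neighbourhood of $[-T,T]$, with $P(\Lambda(\zeta))=a+\zeta^2$ and $\Lambda'\ne0$. If $Q$ is close to $P$ in norm, then $Q$ has a single critical point near $\Lambda(0)$. We denote the corresponding critical value by $v(Q)$. Near $[-T,T]$ we can write $Q\circ\Lambda=v(Q)+\psi^2$, where $\psi$ is holomorphic and close to the identity. So $\Lambda_Q=\Lambda\circ\psi^{-1}$ is defined in a fixed neighbourhood of $[-T,T]$, and
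\begin{equation}\label{chart}
Q(\Lambda_Q(\zeta))=v(Q)+\zeta^2.
\end{equation}
Choose $0<\delta<\eta^2/100$ so small that, if $\|Q-P\|\le3\delta$, then all of this applies, the critical point is not real, $M(2/\eta,Q)\le P(2/\eta)+1$ and
\begin{equation}\label{close}
|\Lambda_Q(\zeta)-\Lambda(\tau)|\le\eta,\quad\text{for }\tau\in[-T,T],\ |\zeta-\tau|\le6\sqrt\delta.
\end{equation}
The derivative of $v(Q+tz)$ at $t=0$ equals the critical point of $Q$, so it is not real.

{\it Step 1: the initial state.} Take a small $t_1>0$ such that $P\pm t_1z\in\PP$ and the numbers $\im v(P\pm t_1z)$ have opposite signs. Take $\delta'>0$ so small that these signs persist when any polynomial of norm $\delta'$ is added. For a large even integer $l$, put $E(z)=\delta'z^l/\|z^l\|$. As $l\to\infty$ we have $E\to0$ locally uniformly, whereas $\|E\|=\delta'$. So we can fix $l$ such that
\begin{equation}\label{E}
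\log E(r)>\Phi(r)/2,\quad\text{for some }r>1/\eta.
\end{equation}
There exists $t_2\in(-t_1,t_1)$ such that the polynomial $P_0=P+t_2z+E$ has a real critical value $a'=v(P_0)$. If $t_1$ and $\delta'$ are small enough, then $\|P_0-P\|\le\delta$ and $|a'-a|\le\delta$. Put $P_t=P_0+tz$, and choose $K$ as in the definition of a state, for all small $t$.

Let $x_0=a'-2\delta$ and $y_0=a'+b^2$. If $0\le r<r'$, then $P_0^\ell(r')/P_0^\ell(r)\to\infty$ as $\ell\to\infty$, by~\eqref{far}. So we can choose $\ell$ such that $x=P_0^\ell(x_0)$ and $y=P_0^\ell(y_0)$ meet the requirements for a state, $x>16/\eta^2$, and $P_0^{-\ell}$ maps $\nb x$ and $\nb y$ to within $\delta/4$ of $x_0$ and $y_0$ respectively. We then choose $W=[-t_0,t_0]$, with $t_0<t_1-|t_2|$, so small that, for $t\in W$,
\begin{equation}\label{markers}
P_t^{-\ell}(\nb x)\subset[x_0-\tfrac\delta2,x_0+\tfrac\delta2],\quad P_t^{-\ell}(\nb y)\subset[y_0-\tfrac\delta2,y_0+\tfrac\delta2],
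\end{equation}
$\|P_t-P\|\le2\delta$ and $|v(P_t)-a'|\le\delta/8$, and such that the numbers $\im v(P_{\pm t_0})$ have opposite signs.

{\it Step 2: a curve with two legs.} Let $\eta_0>0$ be small in terms of all the choices made so far. If $\varrho_t$ is any V-family for $x$ and $y$, then Lemma~\ref{lift} applies to $P_t^\ell$ and $\alpha_t=P_t^{-\ell}\circ\varrho_t$, with accuracy $\eta_0$ and with $S$ a sublevel set of $\varrho_t$. The resulting number $\eta'\le\eta_0$ can be chosen independently of $t$ and of the V-family.

Apply Proposition~\ref{chain} to the state $(P_t,K,x,y,\eta')$, and then use Lemma~\ref{lift} as just described. We obtain curves $U_t$ that $\eta_0$-follow $\alpha_t$, with $\widetilde Q_t^\ell\circ U_t=\beta_t$. Since $\widetilde Q_t^{\ell+N}\circ U_t=\widetilde\Lambda$, each $U_t$ is injective.

Put $a_t=\alpha_t(1)$ and reparametrise $U_t$ by
\[
\tau=\operatorname{sgn}(1-\xi)\sqrt{\alpha_t(\xi)-a_t}.
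\]
The map $(t,\xi)\mapsto(t,\tau)$ is a homeomorphism of $W\times\R$, and now $\chi(U_t(\tau),a_t+\tau^2)\le\eta_0$. By~\eqref{markers},
\begin{equation}\label{tau}
|a_t-x_0|\le\delta/2,\quad0<\tau(\xi_1)\le\sqrt\delta\le\eta\quad\text{and}\quad b\le\tau(0)\le b+\eta.
\end{equation}
Let $v_t=v(\widetilde Q_t)$. Since $\eta_0$ is small, $\|\widetilde Q_t-P\|\le3\delta$, the function $U_t(\tau)$ is continuous on $W\times[-T,T]$, and
\begin{equation}\label{U}
|U_t(\tau)-v_t-\tau^2+2\delta|\le\delta,\quad\text{for }t\in W,\ |\tau|\le T.
\end{equation}
For the same reason, $\im(U_t(\tau)-v_t)$ has a fixed sign on $[-T,T]$ when $t=t_0$, and the opposite sign when $t=-t_0$.

{\it Step 3: the choice of $t$.} Let $W_+$ and $W_-$ be the sets of $t\in W$ for which $U_t$ omits $v_t$ on $[0,T]$ and on $[-T,0]$ respectively. These sets are open in $W$. They cover $W$, since $U_t$ is injective and $U_t(0)\ne v_t$. For $t\in W_\pm$, let $\zeta_t^\pm$ be the continuous square root of $U_t-v_t$ on the corresponding interval that has positive real part at $\pm T$. By~\eqref{U}, the value $\zeta_t^\pm(0)$ is not real. So the sign $s_\pm(t)$ of its imaginary part is locally constant on $W_\pm$.

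At the endpoints of $W$ both roots are principal values, so
\[
s_+(t_0)=s_-(t_0)=-s_+(-t_0)=-s_-(-t_0).
\]
If $s_+=s_-$ on $W_+\cap W_-$, then these functions would combine to give a non-constant, locally constant function on $W$. Hence $s_+\ne s_-$ on a non-empty open set. By Proposition~\ref{chain}(b), we can fix $t$ in this set such that $\widetilde\Lambda$ contains no critical value of any iterate of $Q=\widetilde Q_t$.

{\it Step 4: the curves $\gamma^\pm$.} For this $t$, the functions $\zeta_t^+$ and $-\zeta_t^-$ agree at $0$. Together they form a continuous square root $\zeta$ of $U_t-v_t$ on $[-T,T]$. By~\eqref{U}, the point $\zeta(\tau)$ is within $2\sqrt\delta$ of $\tau$ or of $-\tau$. The first alternative holds at $\pm T$ and so, by continuity, whenever $|\tau|>2\sqrt\delta$. Hence $|\zeta(\tau)-\tau|\le6\sqrt\delta$ on $[-T,T]$. Define
\[
\gamma^\pm(\tau)=\Lambda_Q(\pm\zeta(\tau)),\quad\text{for }|\tau|\le T.
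\]
Then $Q\circ\gamma^\pm=U_t$, by~\eqref{chart}, and we extend $\gamma^\pm$ to $\R$ as lifts of $U_t$. Let $n=1+\ell+N$, and let $\Lambda^*$ be $\widetilde\Lambda$ parametrised as a fold of $Q$. Let $h$ be the homeomorphism that takes $\tau$ to the parameter of $\Lambda^*$.

It remains to check the six properties in Proposition~\ref{step}. Property~(a) follows from~\eqref{E}, since $Q\ge P_t\ge E$ on $[0,\infty)$. The estimate in~(b) follows from~\eqref{close} for $|\tau|\le T$. For $|\tau|>T$ it holds because $|\Lambda(\pm\tau)|$ and $|\gamma^\pm(\tau)|$ both exceed $2/\eta$, by the choice of $T$.

Next we prove~(d). For $1\le i\le\ell+1$, the point $Q^i(\gamma^\pm(\tau))$ is within chordal distance $\eta_0$ of
\[
P_t^{i-1}(a_t+\tau^2)\ge a+\tau^2-4\delta,
\]
by Lemma~\ref{lift}. For $\ell+1\le i\le n$, it is within chordal distance $\eta_0+\eta/4$ of $\infty$, by Proposition~\ref{chain}(c). Since $\eta_0$ is small, (d) follows.

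Finally, (c), (e) and (f) follow from~\eqref{tau} and Proposition~\ref{chain}(d) and~(e). Indeed, $\tau\le0$ corresponds to $\xi\ge1$, and $\eta\le\tau\le b$ implies that $0\le\xi\le\xi_1$. This completes the proof of Proposition~\ref{step}, and hence of Theorem~\ref{example}.\qed

\section{Proof of Theorem~\ref{main} and examples}

\begin{proof}[Proof of Theorem~\ref{main}]
A spider's web is connected and unbounded, so (b) implies (c). By Theorem~\ref{example}, (c) implies (a).

Suppose that (a) holds. Choose $R_0\ge r_\Phi$ such that $2\log r\le\log M(r,f)\le\Phi(r)$ for $r\ge R_0$, and define $R_n$ and $\eps_n$ as in Theorem~\ref{RS}. Then $\log R_n\ge2^n$ and $\eps_n\le\eps(R_n)$. It is enough to show that the sum of $\eps_n$ over the set $\mathcal N=\{n:\eps_n>1/n^2\}$ is finite, and we may assume that $\mathcal N$ is infinite. For large $n\in\mathcal N$,
\[
\log R_{n+2}=\log M(R_{n+1},f)\ge R_n^{1/n^2}\ge\exp\sqrt{\log R_n}.
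\]
So the increasing sequence $u_n=\frac14\sqrt{\log R_n}$ satisfies $u_n\ge1$ and $u_{n+2}\ge\exp u_n$ for these $n$. List them as $n_0<n_1<\cdots$. Since $n_{k+2}\ge n_k+2$, induction gives $R_{n_{2k+1}}\ge R_{n_{2k}}\ge u_{n_{2k}}\ge e_k$. Hence
\[
\sum_{k\ge2}\eps_{n_k}\le2\sum_{k\ge1}\eps(e_k)<\infty,
\]
and (b) follows from Theorem~\ref{RS}.
\end{proof}

We end with some examples. Define $\log^*e_n=n$, and let $\log^*r$ be a linear function of $\log r$ on each interval $[e_n,e_{n+1}]$. For $p>0$ and large $r$, put
\[
\Phi(r)=r^{\eps(r)},\quad\text{where }\eps(r)=(\log^*r)^{-p}.
\]
With $u=\log r$, the derivative of $\log^*r$ with respect to $u$ is at most $2/u$. Hence the derivative of $\log\Phi$ with respect to $u$ is at least $\eps(r)/2\ge2/u$, for large $r$. So $\Phi$ defines a growth function, and $\eps(e_n)=n^{-p}$. This proves the statement in Remark~1 of the introduction. The case $p=1$ of Theorem~\ref{example} gives Corollary~\ref{zero}, since $\eps(r)\to0$. Similarly, the choice $\Phi(r)=r^\rho$ gives a function as in Theorem~\ref{example} of any prescribed order $\rho\in(0,\infty)$.

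\end{document}
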